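\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\sing}{\operatorname{Sing}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tsum}{{\textstyle\sum}}

\begin{document}

\title[Log canonical singularities with arbitrary fundamental group]
{Log canonical 4-fold singularities with arbitrary fundamental group}
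\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Koll\'ar realized the fundamental groups of closed surfaces by resolutions of log canonical 3-fold singularities, and asked whether the groups obtained from log canonical singularities are restricted in any way \cite[Thm.2 and Question 24]{kol11}. This note determines these groups in each dimension $n\geq 3$. We first set up a method for deforming cones, and then use it to prove the next three theorems.

\begin{thm}\label{main.thm}
Let $G$ be a finitely presented group and $n\geq 4$. There are germs of $n$-dimensional log canonical singularities $(0\in X)$ such that $2K_X$ is Cartier and every resolution $p:Y\to X$ satisfies
$$
\pi_1(Y)\cong G\quad\mbox{and}\quad R^1p_*\OO_Y\cong H^1(G,\CC).
$$
In addition, one can impose either one of the following conditions.
\begin{enumerate}
\item The singularity $(0\in X)$ is isolated.
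\item $X\setminus\{0\}$ is terminal and $\pi_1(X\setminus\{0\})\cong G$.
\end{enumerate}
\end{thm}

The main case is $n=4$, and there the statement is sharp. For $G=\ZZ^{10}$ one cannot impose both conditions, and in (1) one cannot make $K_X$ Cartier; see (\ref{sharp.prop}). The dimension cannot be lowered either, since for 3-folds the list of groups is short.

\begin{thm}\label{3fold.thm}
The fundamental groups of resolutions of germs of log canonical 3-fold singularities are exactly the following.
\begin{enumerate}
\item Fundamental groups of compact 2-manifolds, with or without boundary.
\item Fundamental groups of Abelian and bielliptic surfaces.
\item The groups $\ZZ^2\rtimes_A\ZZ$, where $A\in SL_2(\ZZ)$ has finite order.
\item The amalgams $\Lambda_1*_{\Lambda}\Lambda_2$, where $\Lambda$ has index 2 in $\Lambda_i\cong\ZZ^2$ for $i=1,2$.
\end{enumerate}
Each of them is realized by an isolated singularity.
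\end{thm}

The 4-dimensional examples come from dual complexes that are not manifolds. Call a compact, connected polyhedron $F$ of dimension $d\leq 3$ {\it admissible} if every point has a neighborhood homeomorphic to $\RR^d$, to a half space in $\RR^d$, or (when $d=3$) to $\RR^3/\pm1$. Let $F^\circ$ be the complement of the finitely many points of the last type. The next result contains the classification of the dual complexes of isolated log canonical 4-fold singularities.

\begin{thm}\label{dual.thm}
Let $F$ be a nonempty compact polyhedron of dimension $d\leq 3$ and let $n>\max\{d,1\}$. Then $F$ is homeomorphic to the dual complex of an isolated, $n$-dimensional, log canonical singularity $(0\in X)$ iff $F$ is admissible. If $n=d+1$, one can choose $X$ such that $2K_X$ is Cartier and
\begin{enumerate}
\item $\pi_1(Y)\cong\pi_1(F)$ and $R^ip_*\OO_Y\cong H^i(F,\CC)$ for every resolution $p:Y\to X$ and $i>0$,
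\item $\pi_1(X\setminus\{0\})\cong \pi_1(F^\circ)$ if $d\geq 2$ and $F$ has no boundary.
\end{enumerate}
\end{thm}

\begin{say}[Previous results]
For a closed 2-manifold $F$, the examples of \cite{kol11} have $\pi_1(Y)\cong\pi_1(F)$, and their link groups are extensions of $\pi_1(F)$ by cyclic groups. Figueroa and Moraga \cite{fm} removed the cyclic kernel. By gluing toric varieties, they also realized in dimension 4 the fundamental groups of closed 3-manifolds that embed smoothly into $\RR^4$. If one drops the log canonical condition, then all finitely presented groups and all finite connected complexes occur \cite{kk,kol14}.

Several ideas below are borrowed. Perturbing the equations of a cone is proposed in \cite[Question 22]{kol11}, and the use of nodes to identify loops around different divisors is from \cite[Prop.10]{kol11}. As in \cite{fm}, the exceptional divisors are glued from toric varieties; we obtain them from a simplicial form of the Pontryagin--Thom construction. The passage from Theorem \ref{dual.thm} to Theorem \ref{main.thm} rests on a theorem announced by Aitchison and proved by Panov and Petrunin (\ref{facts.say}.1). Kapovich \cite{kap} used a variant of it to construct singular projective surfaces with arbitrary fundamental group.
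\end{say}

\begin{say}[Conventions and results used]\label{facts.say}
Singularities are germs of complex algebraic varieties, represented by small conical analytic neighborhoods. The {\it dual complex} of a log canonical (lc) singularity is the dual complex of the divisors with discrepancy $-1$ on a log resolution. It is well defined up to PL-homeomorphism and can be computed on any dlt modification \cite{dfkx}. A {\it logCY pair} is a projective dlt pair $(V,\Delta)$ with $K_V+\Delta\sim_{\QQ}0$. Besides the standard results in \cite{km,kol13}, we use the following.
\begin{enumerate}
\item Every finitely presented group is the fundamental group of an admissible 3-dimensional polyhedron without boundary \cite[Thm.1.4 and Cor.1.5]{pp}.
\item A resolution of an analytic space underlying a klt pair induces an isomorphism on $\pi_1$ \cite{tak}.
\item If $\Gamma$ acts properly discontinuously on a simply connected, locally finite polyhedron, then $\pi_1$ of the quotient is $\Gamma$ modulo the subgroup generated by the elements that have fixed points \cite{arm}.
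\item The dual complex $\DD$ of a logCY pair $(V,\Delta)$ is pure dimensional, and $H^i(\DD,\QQ)=0$ for $0<i<\dim\DD$. The links of its vertices are again dual complexes of logCY pairs. If $\DD$ is disconnected, then $\lfloor\Delta\rfloor$ has exactly 2 components, and birationally they are sections of a $\PP^1$-fibration \cite[Thm.2, 15, 16]{kx}.
\item The Albanese morphism of a logCY pair $(V,\Delta)$ is surjective \cite{zha}, and so is its restriction to every component of $\lfloor\Delta\rfloor$ \cite[Prop.19]{kx}.
\end{enumerate}
\end{say}

\subsection*{Singularities with prescribed tangent cones}{\ }

We need to realize a local complete intersection $Z$ as an exceptional divisor, compatibly with a group action and with control over the local equations of the total space. Write $T_Z={\mathcal H}om(\Omega_Z,\OO_Z)$ and $\TT^1_Z={\mathcal E}xt^1(\Omega_Z,\OO_Z)$.

\begin{prop}\label{cone.prop}
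Let $Z$ be a reduced, connected, projective, local complete intersection of positive dimension, with an action of a finite group $H$. Let $L$ be an $H$-linearized very ample line bundle. Assume that $A:=\sum_{a\geq0}H^0(Z,L^a)$ is generated in degree 1 and that
$$
H^i(Z,{\mathcal G}\otimes L^a)=0\quad\mbox{for $i,a\geq1$ and ${\mathcal G}\in\{\OO_Z,T_Z,\TT^1_Z\}$.}
$$
Fix $e\geq 1$ and an invariant section $g\in H^0(Z,\TT^1_Z\otimes L^e)$. Then there is a germ $(0\in\tilde X)$ of depth $\geq 2$, with an $H$-action, whose blow-up $\pi:\tilde Y\to\tilde X$ at the origin has the following properties.
\begin{enumerate}
\item The exceptional divisor is $Z$ and its conormal bundle is $L$, equivariantly.
\item Locally along $Z$, a suitable equation $t$ of $Z$ exhibits $\tilde Y$ as a deformation of $Z$ that is trivial modulo $t^e$ and has class $g$ modulo $t^{e+1}$.
\item $R^i\pi_*\OO_{\tilde Y}\cong H^i(Z,\OO_Z)$ for $i>0$.
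\item If $\omega_Z\cong\OO_Z$, then a generator of $\omega_Z$ lifts to a generator of $\omega_{\tilde Y}(Z)$ on which $H$ acts by the same character.
\end{enumerate}
\end{prop}

Proof. Write $A=P/I$, where $P=\operatorname{Sym}H^0(Z,L)=\CC[u_0,\dots,u_r]$, and let $\NN$ be the normal bundle of $Z\subset\PP^r$. The Euler sequence and
$$
0\to T_Z\to T_{\PP^r}|_Z\to\NN\to\TT^1_Z\to0
$$
show that $H^1(Z,\NN\otimes L^a)=0$ for $a\geq1$, and that $g$ lifts to an invariant section $\tilde g$ of $\NN\otimes L^e$. Choose an equivariant graded presentation
$$
P\otimes V_2\stackrel{S_0}{\longrightarrow}P\otimes V_1\stackrel{Q_0}{\longrightarrow}P\to A\to0 .
$$
Let $R=\ker Q_0$ and let $R_0\subset R$ be generated by the Koszul relations. The obstruction module $T^2_A$ is defined by the exact sequence
$$
0\to\Hom(I,A)\to\Hom(P\otimes V_1,A)\to\Hom(R/R_0,A)\to T^2_A\to0;
$$
see \cite[Secs.3 and 10]{har}. Since $A=\sum_{a\in\ZZ}H^0(Z,L^a)$, each of the three $\Hom$ modules is the full module of twisted sections of its sheaf. Since $Z$ is a local complete intersection, $T^2_A$ is supported at the vertex. Thus the degree $a$ part of $T^2_A$ injects into $H^1(Z,\NN\otimes L^a)$, and so it vanishes for $a\geq1$. We also see that $\tilde g$ is a homomorphism $I\to A$ of degree $e$.

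We look for formal power series
$$
Q=Q_0+Q_e+Q_{e+1}+\cdots,\qquad S=S_0+S_e+S_{e+1}+\cdots
$$
with $QS=0$, where $Q_a,S_a$ are equivariant and raise the degree by $a$. Take $Q_e$ to be a lift of $\tilde g\circ Q_0$. Then $Q_eS_0$ has image in $I$, which gives $S_e$. For $a>e$, the obstruction to finding $Q_a,S_a$ lies in the degree $a$ part of $T^2_A$, hence a solution exists. The equation for $(Q_a,S_a)$ is affine linear, so averaging makes the solution equivariant.

The equivariant tails $Q-Q_0-Q_e$ and $S-S_0-S_e$ lie in the completions of finitely generated $P^H$-modules, and so does $QS$. After choosing presentations of these modules, $QS=0$ becomes a finite system of polynomial equations over $P^H$. By Artin approximation \cite[1.10]{art}, it has a solution over the henselization of $P^H$ at the origin. Using this solution, set $\tilde X:=(Q=0)\subset\CC^{r+1}$.

All relations among the initial forms $Q_0$ lift. Therefore the tangent cone of $\tilde X$ is $\spec A$, which has depth $\geq 2$. This proves (1) and the claim about the depth. On the chart $u=t\cdot(1,x)$, the equations
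$$
Q_0(1,x)+t^eQ_e(1,x)+t^{e+1}Q_{e+1}(1,x)+\cdots=0
$$
define a flat family over the $t$-line, again because the relations lift. So they define $\tilde Y$, proving (2).

The powers of the ideal sheaf of $Z$ have successive quotients $L^a$, and these have no higher cohomology for $a\geq 1$. The theorem on formal functions gives $R^i\pi_*\OO_{\tilde Y}(-Z)=0$ for $i>0$, hence (3). If $\omega_{\tilde Y}(Z)|_Z=\omega_Z$ is trivial, it gives $R^1\pi_*\omega_{\tilde Y}=0$ in the same way. Thus the generator lifts, and we project the lift to the appropriate eigenspace. \qed

\medskip

If $L_0$ is ample and $L_1$ is arbitrary, then $L=L_0^m\otimes L_1$ satisfies the assumptions for $m\gg1$. This follows from Fujita's vanishing theorem \cite[1.4.35]{laz}, applied to the three sheaves on $Z$ and to the ideal sheaf of the diagonal on $Z\times Z$.

\subsection*{Construction of reducible Calabi--Yau varieties}{\ }

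Let a finite group $H$ act smoothly and faithfully on a closed manifold $N$ of dimension $d\geq 1$. We call $N$ a {\it framed $H$-manifold} if, for some $k$, there is an equivariant local diffeomorphism
$$
\phi:N\times\RR^k\to\RR^{d+k},
$$
where $H$ acts trivially on $\RR^k$ and by diagonal matrices with entries $\pm1$ on $\RR^{d+k}$. The latter action need not be faithful. An equivariant immersion $N\to\RR^{d+k}$ whose normal bundle has an invariant frame gives such a $\phi$.

\begin{prop}\label{CY.prop}
For every connected framed $H$-manifold $N$ of dimension $d$ there is a reduced, connected, projective, local complete intersection $Z=Z(N)$ of dimension $d$, with an $H$-action, such that
\begin{enumerate}
\item $\omega_Z\cong\OO_Z$ and $H$ acts on $H^0(Z,\omega_Z)$ by $\pm1$,
\item $N$ is an equivariant retract of $Z$ and $\pi_1(N)\cong\pi_1(Z)$ via the inclusion,
\item $H^i(Z,\OO_Z)\cong H^i(N,\CC)$ as $H$-modules.
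\end{enumerate}
\end{prop}

We encode $N$ by a coloring of a triangulation in (\ref{color.say}), and turn the colors into monomial equations in (\ref{glue.say}).

\begin{say}[Colored triangulations]\label{color.say}
Take the barycentric subdivision of the cubical grid of mesh $1/q$ on $\RR^{d+k}$, where $q\gg1$. Let $B\subset\RR^k$ be the closed unit ball. The lifts by $\phi$ of the maximal simplices that meet $N\times B$, together with their faces, form a finite invariant complex $\KK_0\subset N\times\RR^k$.

Let $\psi=(\psi_1,\dots,\psi_k):|\KK_0|\to\RR^k$ be an invariant map, affine on every simplex, whose values at the vertices are rational and within $q^{-2}$ of the second projection $\operatorname{pr}_2$. Then $\psi-\operatorname{pr}_2$ and its derivatives on the simplices are $O(1/q)$. So, for small $b\in\RR^k$ and any $x\in N$, the map $y\mapsto y-\psi(x,y)+b$ is a contraction of $B$ into $\frac12B$. It follows that $\psi^{-1}(b)$ is the graph of a continuous invariant function $N\to\frac12B$. In particular, it is equivariantly homeomorphic to $N$.

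Place $\RR^{d+k}$ at height 1 in $\RR^{d+k+1}$, with $H$ fixing the last coordinate. Choose a finite invariant set of rational hyperplanes that includes the coordinate hyperplanes, the spans of the codimension 1 simplices of $\KK_0$, and the hyperplanes given by the nonconstant restrictions of the $\psi_j$ to the maximal simplices. It defines a projective fan. By equivariant resolution, this has a smooth, projective, invariant refinement $\Sigma_1$. Let $\Sigma$ be the barycentric subdivision of $\Sigma_1$, formed using the sums of the primitive generators. It is again smooth and projective.

These fans induce triangulations $\KK_1$ and $\KK$ of $|\KK_0|$. Each $\psi_j$ has constant sign on every open simplex of $\KK_1$, and the vertices of a simplex $\sigma\in\KK$ correspond to a flag in $\KK_1$. This has two consequences.
\begin{enumerate}
\item The vertices of $\sigma$ lie in different $H$-orbits.
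\item The vertices of $\sigma$ where $\psi_j\neq0$ form a final segment $\sigma_j$ of the flag, and $\psi_j$ has the same sign at all of them.
\end{enumerate}

Give a vertex $v\in\KK$ the {\it color} $j\in\{0,\dots,k\}$ if
$$
\psi_1(v),\dots,\psi_j(v)>0\quad\mbox{and}\quad\psi_{j+1}(v)=\dots=\psi_k(v)=0.
$$
Some vertices get no color. A simplex is {\it full} if all $k+1$ colors appear on it. By (2), every vertex of a full simplex is colored.

\medskip
{\it Claim \ref{color.say}.3. Let $b=(\epsilon,\epsilon^2,\dots,\epsilon^k)$ with $0<\epsilon\ll1$. Then $\psi^{-1}(b)$ meets the interior of every full simplex and is disjoint from all other simplices.}
\medskip

Proof. Let $v_0,\dots,v_k$ span a simplex, with $v_j$ of color $j$. The system $b=\sum_{j\geq1}a_j\psi(v_j)$ is triangular, and its solution satisfies $a_j\sim\epsilon^j/\psi_j(v_j)$. Thus $a_1,\dots,a_k$ and $1-\sum a_j$ are positive. So $\psi^{-1}(b)$ meets the interior of every minimal full simplex. Every vertex of a full simplex lies on a minimal full face, and averaging over these faces proves the first assertion.

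Conversely, let $b=\sum_{v\in\sigma}a_v\psi(v)$ be a convex combination. By (2), all $\psi_j$ are nonnegative on $\sigma$, and $s_j:=\sum_{v\in\sigma_j}a_v$ lies between two fixed positive multiples of $\epsilon^j$. Hence $1>s_1>\dots>s_k>0$. The $\sigma_j$ are totally ordered by inclusion, so $\sigma\supsetneq\sigma_1\supsetneq\dots\supsetneq\sigma_k\neq\emptyset$. Thus $\sigma$ is full. \qed
\medskip

We identify $N$ with $\psi^{-1}(b)$. The polytopes $N_\sigma:=\sigma\cap\psi^{-1}(b)$ have dimension $\dim\sigma-k$. They form a regular cell decomposition of $N$ whose face poset is the poset of full simplices.
\end{say}

\begin{say}[Gluing the toric charts]\label{glue.say}
Let $\PP_\Sigma$ be the toric variety of $\Sigma$; it has dimension $d+k+1$. A full simplex $\sigma$ determines an affine chart $U_\sigma\subset\PP_\Sigma$ with closed orbit $O_\sigma$. This chart is the product of a torus and of an affine space with coordinates $\{x_v:v\in\sigma\}$. Set
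$$
f_j:=\prod_{v\in\sigma\ \text{of color } j}x_v
\quad\mbox{and}\quad
Z_\sigma:=(f_0=\dots=f_k=0)\subset U_\sigma .
$$
The $f_j$ involve disjoint sets of variables, so $Z_\sigma$ is a reduced complete intersection of dimension $d$. It is the union of the orbits $O_\tau$ for the full faces $\tau\subset\sigma$, and $Z_\tau=Z_\sigma\cap U_\tau$ is open in it. We glue $Z_\sigma$ to $Z_{\sigma'}$ along $Z_{\sigma\cap\sigma'}$ whenever $\sigma\cap\sigma'$ is full, and call the result $Z$. The intersections are taken in $\KK$, not in $\Sigma$. The group $H$ acts on $Z$, and there is a quasi-finite morphism $Z\to\PP_\Sigma$.

A full simplex lies in the interior of $|\KK|$, so its star in $\KK$ maps isomorphically to its star in $\Sigma$. Hence the closure $\bar O_\sigma\subset Z$ maps isomorphically to the orbit closure in $\PP_\Sigma$. In particular the irreducible components of $Z$ are smooth projective toric varieties. By the valuative criterion $Z$ is separated and proper. It is therefore finite over $\PP_\Sigma$, hence projective.

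The divisor $(f_0\cdots f_k=0)$ is the whole toric boundary of $U_\sigma$. Thus the residue of the torus invariant volume form along $f_0,\dots,f_k$ generates $\omega_{Z_\sigma}$. These residues glue, since the colors are ordered globally. The group $H$ multiplies the volume form by $\pm1$. This proves (\ref{CY.prop}.1).

Let $Z_{\geq0}\subset Z$ be the nonnegative real part. Taking absolute values gives an equivariant retraction $Z\to Z_{\geq0}$. The moment map of an invariant polarization of $\PP_\Sigma$ identifies each $(\bar O_\sigma)_{\geq0}$ with a polytope. So $Z_{\geq0}$ is a polytopal complex whose face poset is opposite to that of $N$. Their barycentric subdivisions are equivariantly isomorphic, hence $Z_{\geq0}\cong N$.

Cover $Z$ by its irreducible components and $Z_{\geq0}$ by the corresponding polytopes. The two covers have the same nerve. Every nonempty intersection of components is some $\bar O_\sigma$. It is simply connected, its structure sheaf has no higher cohomology, and its nonnegative part is contractible. Van Kampen's theorem now gives (\ref{CY.prop}.2). The Mayer--Vietoris complex of the structure sheaves of these intersections resolves $\OO_Z$, as one checks on each monomial. This gives (\ref{CY.prop}.3). \qed
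\end{say}

\begin{say}[Fixed points and line bundles]\label{fixed.say}
A formal sum $D=\sum a_vD_v$ over the vertices of $\KK$ defines the divisor $\sum_{v\in\sigma}a_v(x_v=0)$ on each $U_\sigma$. The restrictions of the associated line bundles glue to a line bundle $\OO_Z(D)$, which is $H$-linearized if $D$ is invariant. Let $M_j$ be the line bundle given by the sum of all vertices of color $j$. On each chart $\bigoplus_jM_j$ is the normal bundle of $Z_\sigma\subset U_\sigma$, so there is an equivariant surjection $\bigoplus_jM_j\to\TT^1_Z$.

Suppose that $1\neq h\in H$ fixes a point $z\in O_\sigma$. By (\ref{color.say}.1) it fixes $\sigma$ pointwise. The lattice $\ZZ^{d+k+1}$ is the direct sum of the two eigenlattices of $h$. So we can choose the coordinates on $U_\sigma$ such that $h$ fixes every $x_v$, and fixes or inverts each torus coordinate. The number of inverted coordinates is the multiplicity of the eigenvalue $-1$ on the tangent space of $N$ at a point of $N_\sigma$. It is positive, since the action on $N$ is faithful. We conclude the following.
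\begin{enumerate}
\item The element $h$ fixes $N_\sigma$ pointwise, but does not fix $O_\sigma$ pointwise. It acts trivially on the fiber of $\OO_Z(D)$ at $z$ for every invariant $D$.
\item If $h$ has only finitely many fixed points on $N$, then $z$ is a smooth point of $Z$ and $h$ acts by $-1$ on $T_zZ$.
\end{enumerate}
We also need one component on which the line bundles can be prescribed.
\begin{enumerate}\setcounter{enumi}{2}
\item If $d\geq2$, there is an irreducible component $Z^*\subset Z$ of Picard number $\geq2$ such that every line bundle on $Z^*$ is $\OO_Z(D)|_{Z^*}$ for some invariant $D$.
\end{enumerate}
Indeed, some point of $N$ has trivial stabilizer and $q\gg 1$. So there is a minimal full simplex $\tau$ such that the $H$-translates of its star are disjoint. Set $Z^*=\bar O_\tau$. For $v$ in the link of $\tau$, the sums $\sum_hD_{hv}$ restrict to the toric boundary divisors of $Z^*$, and these generate $\pic(Z^*)$. Finally, the link of a simplex in a barycentric subdivision is a flag complex. For $d\geq 2$ the fan of $\PP^d$ is not flag, so $Z^*$ has Picard number $\geq2$.
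\end{say}

\subsection*{Construction of log canonical singularities}{\ }

We apply (\ref{cone.prop}) to $Z(N)$ and divide by $H$. A character $\chi$ prescribes the action in the normal direction, and so decides whether the quotient singularity is isolated. An extra factor $W$ is included for use in Theorems \ref{3fold.thm} and \ref{dual.thm}.

\begin{prop}\label{lc.prop}
Let $N$ be a connected framed $H$-manifold of dimension $d$ and $\chi:H\to\{\pm1\}$ a character. Let $W$ be an Abelian variety, possibly a point, on which $H$ acts, not necessarily fixing the origin. Assume that either
\begin{enumerate}
\item[(a)] $\ker\chi$ acts freely on $N$, or
\item[(b)] $d=3$, $H$ is generated by an involution with finitely many fixed points, $\chi=1$ and $W$ is a point.
\end{enumerate}
Then there is an lc germ $(0\in X)$ of dimension $d+\dim W+1$ such that the following hold for every resolution $p:Y\to X$.
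\begin{enumerate}
\item In case (a), the singularity is isolated and its dual complex is homeomorphic to $N/H$. In case (b), the singularities of $X\setminus\{0\}$ are of the form $\CC\times(\CC^3/\pm1)$.
\item $\pi_1(Y)\cong\pi_1\bigl((N\times W)/H\bigr)$.
\item If $W$ is a point, then $2K_X$ is Cartier and $R^ip_*\OO_Y\cong H^i(N/H,\CC)$ for $i>0$.
\item Assume that $W$ is a point, $d\geq2$ and $H$ acts freely outside a finite subset of $N$. Then $\pi_1(X\setminus\{0\})$ is the orbifold fundamental group of $N/H$ in case (a), and $\pi_1(N/H)$ in case (b).
\end{enumerate}
\end{prop}

The proof takes up (\ref{choice.say}--\ref{link.say}).

\begin{say}[Choice of the deformation]\label{choice.say}
Set $Z:=Z(N)\times W$. We call the $O_\sigma\times W$ its {\it strata}, and keep the notation $M_j$ for the pull-backs. Let $e=1$ if $H$ acts freely outside a finite subset of $N$, and $e=2$ otherwise.

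Let $L_0$ be the pull-back of an ample line bundle on $Z/H$. Under the assumptions of (\ref{lc.prop}.4), choose a basis of $\pic(Z^*)$ such that $L_0|_{Z^*}$ is a multiple of the first basis element. By (\ref{fixed.say}.3) there is an invariant $D$ such that $L_1:=\OO_Z(D)$ restricts to the second. In all other cases set $L_1:=\OO_Z$. For $m\gg1$ let
$$
L:=L_0^m\otimes L_1,\quad\mbox{with the linearization twisted by $\chi$.}
$$
By (\ref{fixed.say}.1), the stabilizer of any point acts on the fiber of $L$ by $\chi$. In the situation of (\ref{lc.prop}.4), the class of $L|_{Z^*}$ is primitive.

If $e=1$, then $H$ acts freely on $\sing Z$ by (\ref{fixed.say}.2). If $e=2$, then all stabilizers act trivially on the fibers of $M_j\otimes L^e$. In both cases $(M_j\otimes L^e)|_{\sing Z}$ descends to $(\sing Z)/H$. Hence, for $m\gg1$, the invariant sections of $M_j\otimes L^e$ have no base points on $\sing Z$. Choose general invariant sections $g_0,\dots,g_k$. By Bertini's theorem, their zero sets are smooth and meet transversally on every stratum contained in $\sing Z$.

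Let $g\in H^0(Z,\TT^1_Z\otimes L^e)$ be the image of $(g_0,\dots,g_k)$. Let $Z\subset\tilde Y\to\tilde X$ be given by (\ref{cone.prop}), and set $X:=\tilde X/H$.
\end{say}

\begin{say}[Local equations]\label{local.say}
Let $z\in O_\sigma\times W$. By (\ref{cone.prop}.2), near $z$ we can write $\tilde Y$ as
$$
\bigl(f_j=t^eg'_j:\ 0\leq j\leq k\bigr)\subset U_\sigma\times W\times\CC_t,
$$
where $(g'_j|_{t=0})$ and $(g_j)$ have the same image in $\TT^1_Z$. If the color $j$ appears at least twice on $\sigma$, then all partial derivatives of $f_j$ vanish on the stratum, so $g'_j=g_j$ there.

If the color $j$ appears only once, the $j$th equation eliminates a variable. If it is repeated and $g_j(z)\neq0$, we absorb $g'_j$ into one of the $x_v$. For the remaining colors we use $y_j:=g'_j$ as new coordinates, which is possible by transversality. Up to a smooth factor, $\tilde Y$ is therefore analytically isomorphic to
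$$
\bigl(f_j=t^e\ \mbox{ for } j\in J_1,\quad f_j=t^ey_j\ \mbox{ for } j\in J_2\bigr),
\eqno{(\ref{local.say}.1)}
$$
and $Z=(t=0)$. This complete intersection is smooth where $t\neq0$ and at the generic points of $Z$. So it is a normal Gorenstein toric variety, and in particular klt. Its toric boundary is $Z+\sum_{j\in J_2}(y_j=0)$.

It follows that $(0\in\tilde X)$ is a normal isolated singularity and that $(\tilde Y,Z)$ is lc. No lc center is contained in one of the Cartier divisors $(y_j=0)$, since adding that divisor keeps the pair lc. The points where $J_2\neq\emptyset$ form a closed subset of $Z$ that contains no stratum, and outside it $(\tilde Y,Z)$ is toroidal. Hence the lc centers of $(\tilde Y,Z)$ are exactly the closures of the strata.
\end{say}

\begin{say}[The quotient]\label{quot.say}
Let $h\neq1$ fix a point $z\in Z$. We can choose the local equation of $Z$ such that $h^*t=\chi(h)t$. In case (a) we have $\chi(h)=-1$, since $h$ has a fixed point on $N$. So the fixed locus of $h$ is contained in $Z$, and $H$ acts freely on $\tilde X\setminus\{0\}$. In case (b), $\tilde Y$ is smooth at $z$ and $h$ has eigenvalues $(-1,-1,-1,1)$ by (\ref{fixed.say}.2). This gives the singularities claimed in (\ref{lc.prop}.1).

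In both cases $\tilde Y\to\tilde Y/H$ is \'etale in codimension 1. By (\ref{cone.prop}.4), $\omega_{\tilde Y}(Z)$ has a generator that is an $H$-eigenvector, and its square is invariant if $W$ is a point. Hence $K_X$ is $\QQ$-Cartier, and $2K_X$ is Cartier if $W$ is a point. Moreover $(\tilde Y/H,Z/H)\to X$ is crepant, so $X$ is lc.

Next we compute the dual complex in case (a). By (\ref{fixed.say}.1), $H$ acts freely at a general point of every stratum. By (\ref{color.say}.1), different components of $Z$ in the same $H$-orbit are disjoint. So an open subset of $(\tilde Y/H,Z/H)$ that meets all lc centers is a toroidal embedding without self-intersections \cite{kkms}. Its strata along $Z/H$ correspond to the $H$-orbits of full simplices. The cross section of its cone complex is thus a regular cell complex with the same face poset as $N/H$, hence it is homeomorphic to $N/H$. Take a projective toroidal resolution of this open set and extend it to a log resolution of $(\tilde Y/H,Z/H)$. Every stratum of the divisors with discrepancy $-1$ maps onto an lc center, so it meets the toroidal part. Therefore the dual complex is a subdivision of the cross section. This completes (\ref{lc.prop}.1).

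The space $\tilde Y/H$ is klt, so it has rational singularities. For $i>0$ we get from (\ref{cone.prop}.3) that $R^ip_*\OO_Y\cong H^i(Z,\OO_Z)^H$. Together with (\ref{CY.prop}.3), this proves (\ref{lc.prop}.3).

By (\ref{facts.say}.2) we have $\pi_1(Y)\cong\pi_1(\tilde Y/H)\cong\pi_1(Z/H)$. Let $\Gamma$ be the group of all lifts of elements of $H$ to the universal cover of $N\times W$. The equivariant inclusions $N\times W\subset Z\subset\tilde Y$ are isomorphisms on $\pi_1$, so $\Gamma$ plays the same role for $Z$ and for $\tilde Y$. Since $N\times W$ is an equivariant retract of $Z$, the same elements of $\Gamma$ have fixed points on the universal covers of these two spaces. Now (\ref{facts.say}.3) gives (\ref{lc.prop}.2).
\end{say}

\begin{say}[The fundamental group of the link]\label{link.say}
We are in the situation of (\ref{lc.prop}.4), so $e=1$. We claim that
$$
\pi_1(\tilde Y\setminus Z)\to\pi_1(\tilde Y)\quad\mbox{is an isomorphism.}
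\eqno{(\ref{link.say}.1)}
$$
In the local model (\ref{local.say}.1), the complement of $Z$ is homotopy equivalent to the torus $(f_j=t:j\in J_1)$. Its fundamental group is generated by the loops along which $t$ and exactly one variable of each color $j\in J_1$ wind once. These are small loops around the components of $Z$. Suppose that all such loops are trivial in $\tilde Y\setminus Z$. Then every covering of $\tilde Y\setminus Z$ is trivial near each point of $Z$, so it extends uniquely to a covering of $\tilde Y$, and (\ref{link.say}.1) follows.

Consider a stratum of codimension 1 in $Z$, with repeated color $j$. It has positive dimension, and $g_j$ is a general section of an ample line bundle, taken from a system without base points on the closure of the stratum. So $g_j$ vanishes somewhere on the stratum. There $\tilde Y$ has a node $(x_1x_2=ty)$, and the local fundamental group of the complement of $Z$ is $\ZZ$, detected by the winding number of $t$. Thus the loops around the two components through the stratum are homotopic. Since $Z$ is connected in codimension 1, it remains to show that the loop around $Z^*$ is trivial.

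Let $C\to Z^*$ be the circle bundle of $\OO_{\tilde Y}(Z)|_{Z^*}=L^{-1}|_{Z^*}$, and let $C^\circ$ be its restriction to the open orbit. A tubular neighborhood gives a homomorphism $\pi_1(C^\circ)\to\pi_1(\tilde Y\setminus Z)$ that sends the fiber to the loop around $Z^*$. The kernel of $\pi_1(C^\circ)\to\pi_1(C)$ is normally generated by small loops, one around each toric boundary divisor of $Z^*$, along which $t$ is constant. We may place these loops near the nodes, where they are trivial in $\tilde Y\setminus Z$. So the homomorphism factors through $\pi_1(C)$. The latter group is trivial, since $Z^*$ is simply connected and $L|_{Z^*}$ is primitive. This proves (\ref{link.say}.1).

Consequently $X\setminus\{0\}$ is the quotient by $\Gamma$ of the universal cover of $\tilde Y\setminus Z$, which is an open subset of the universal cover of $\tilde Y$. In case (a) the action is free, so $\pi_1(X\setminus\{0\})\cong\Gamma$. In case (b) the fixed loci are curves transversal to $Z$, so an element of $\Gamma$ with a fixed point also has one that does not lie over $Z$. By (\ref{facts.say}.3), $\pi_1(X\setminus\{0\})\cong\pi_1(\tilde Y/H)\cong\pi_1(N/H)$. This completes the proof of (\ref{lc.prop}). \qed
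\end{say}

\subsection*{Construction of the 3-fold and 4-fold examples}{\ }

It remains to find framed manifolds. The key point is that an isolated fixed point in dimension 3 gives no obstruction to a framing.

\begin{lem}\label{frame.lem}
Let $N$ be a closed oriented 3-manifold, not necessarily connected, and $\alpha$ an orientation reversing smooth involution with finitely many fixed points. Then $N$ is a framed $\langle\alpha\rangle$-manifold.
\end{lem}

Proof. Let $\RR_-$ be the sign representation. First we construct an equivariant isomorphism of vector bundles
$$
\theta:TN\oplus\RR\to N\times(\RR_-^3\oplus\RR).
$$
Remove small invariant open balls around the fixed points, and let $M$ be the quotient of the rest. The line bundle on $M$ associated to $\RR_-$ is the orientation bundle $\lambda$. Wu's formula, applied to the double of $M$, gives $w_2(M)=w_1(M)^2$. Hence $TM\oplus\RR$ and $\lambda^{\oplus3}\oplus\RR$ have the same $w_1$ and $w_2$. These classes determine a rank 4 bundle on a 3-complex, because $\pi_2(O(4))=0$. So $\theta$ exists outside the balls.

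On each ball choose coordinates with $\alpha(x)=-x$. After a homotopy, the restriction of $\theta$ to the boundary is a map
$$
\theta:S^2\to O(4)\quad\mbox{with}\quad\theta(-x)=J\theta(x)J,\quad\mbox{where } J=\diag(-1,-1,-1,1).
$$
We need to extend it equivariantly over the ball. For this purpose we may multiply $\theta$ by any constant diagonal matrix, since these commute with $J$. So assume that $\theta$ maps to $SO(4)$, and lift it to $\tilde\theta:S^2\to\operatorname{Spin}(4)$. Let $c$ be the automorphism of $\operatorname{Spin}(4)$ that covers conjugation by $J$. Then $\tilde\theta(-x)=\pm c\bigl(\tilde\theta(x)\bigr)$ with a constant sign.

The matrix $\diag(-1,1,1,-1)$ lifts to the element $e_1e_4$ of the Clifford algebra, and $c(e_1e_4)=-e_1e_4$. Multiplying by it if necessary, we make the sign positive. Now $\tilde\theta$ is a section of a bundle of groups over $\RR\PP^2$ whose fiber $\operatorname{Spin}(4)$ is 2-connected. It is therefore homotopic to the unit section, and $\theta$ extends over the ball.

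At a fixed point $x$, the map $\theta$ sends $T_xN$ isomorphically onto $\RR^3_-$. Choose an equivariant smooth map $u:N\to\RR_-^3$ with this differential at every fixed point. Choose also an invariant smooth map $v:N\to\RR^l$ that is an immersion away from the fixed points. (Near a fixed point use the quadratic monomials, elsewhere use coordinates on the quotient, and multiply by cut-off functions.) Set
$$
\iota:=(u,0,v):N\to\RR^3_-\oplus\RR\oplus\RR^l.
$$
The bundle maps $(1-s)(\theta|_{TN},0)+s\,d\iota$ are injective for $0\leq s\leq1$. Indeed, at the fixed points they do not depend on $s$, and elsewhere their last component is injective for $s>0$. Thus $\iota$ is an immersion. Its normal bundle is equivariantly isomorphic to the cokernel of $(\theta|_{TN},0)$, which is $N\times\RR^{1+l}$ with trivial action on the second factor. \qed

\begin{say}[Existence in Theorem \ref{dual.thm}]\label{exist.say}
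If $F$ is a point, take a cone over an Abelian variety. Let $F$ be admissible of dimension $d\geq1$. Since $d\leq 3$, we can give it a smooth structure, with orbifold points $\RR^3/\pm1$.

Assume first that $F$ has no boundary. Let $N\to F$ be the orientation double cover, branched at the orbifold points, with involution $\alpha$. It is framed by (\ref{frame.lem}). (If $d<3$, apply the lemma to $N\times(S^1)^{3-d}$ and restrict $\phi$ to a neighborhood of $N\times\{\mbox{point}\}$.) Set $H=\langle\alpha\rangle$ and $\chi(\alpha)=-1$.

If $F$ has a boundary, let $(N',\alpha)$ be obtained in this way from the double of $F$. Choose an invariant smooth function $\rho$ on $N'$, with regular value 0, such that $(\rho\geq0)$ is the preimage of one copy of $F$. Set
$$
N:=\bigl(s^2=\rho\bigr)\subset N'\times\RR_s,\qquad H:=\langle\alpha,\beta\rangle,\qquad\chi(\alpha)=\chi(\beta)=-1,
$$
where $\beta$ changes the sign of $s$. The invariant function $s^2-\rho$ trivializes the normal bundle of $N$ in $N'\times\RR$, so $N$ is a framed $H$-manifold. The element $\alpha\beta$ acts freely, since $\alpha$ has no fixed points on $(\rho=0)$.

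In both cases $N/H=F$ and $\ker\chi$ acts freely. If $N$ is disconnected, replace it by a connected component and $H$ by its stabilizer. Now apply case (a) of (\ref{lc.prop}), with $W$ of dimension $n-d-1$ and trivial action on $W$. If $F$ has no boundary, its orbifold fundamental group is $\pi_1(F^\circ)$, since removing points from a 3-manifold does not change $\pi_1$. \qed
\end{say}

\begin{say}[Proof of Theorem \ref{main.thm}]
Let $n=4$. By (\ref{facts.say}.1) there is an admissible 3-dimensional $F$ without boundary such that $\pi_1(F)\cong G$. Then $H^1(F,\CC)\cong H^1(G,\CC)$. Write $F=N/H$ as in (\ref{exist.say}). Case (a) of (\ref{lc.prop}) gives a singularity satisfying (\ref{main.thm}.1). Case (b) gives one satisfying (\ref{main.thm}.2), because $\CC\times(\CC^3/\pm1)$ is terminal. (If $H=1$, the first singularity already satisfies both conditions.)

For $n\geq5$ no group action is needed. Embed a finite 2-complex with fundamental group $G$ into $\RR^n$, and let $N$ be the boundary of a smooth regular neighborhood. It is framed, and $\pi_1(N)\cong G$ since the complex has codimension $\geq3$. Apply (\ref{lc.prop}) with $H=1$ and $W$ a point. \qed
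\end{say}

\begin{say}[Existence in Theorem \ref{3fold.thm}]
The groups (\ref{3fold.thm}.1) are given by Theorem \ref{dual.thm} with $d=2$. The groups (\ref{3fold.thm}.2) are given by cones over the surfaces in question. For the other two classes we use case (a) of (\ref{lc.prop}), with $N=S^1$ and $W$ an elliptic curve.

A matrix $A\in SL_2(\ZZ)$ of finite order $r$ is induced by an automorphism of some $W$. Let $H=\ZZ/r$ act on $W$ through it and on $N$ by rotations, and take $\chi=1$. The immersion $N\to N/H\subset\RR^2$ gives a framing. The space $(N\times W)/H$ is the mapping torus, with fundamental group $\ZZ^2\rtimes_A\ZZ$.

For (\ref{3fold.thm}.4), let $N\subset\RR^2$ be the unit circle, $H$ the group generated by the two coordinate reflections, and $\chi=\det$. Let the $i$th reflection act on $W=\CC/\Lambda$ as translation by the nonzero element of $\Lambda_i/\Lambda$. Then $(N\times W)/H$ is the double mapping cylinder of $\CC/\Lambda_1\leftarrow W\to\CC/\Lambda_2$, with fundamental group $\Lambda_1*_\Lambda\Lambda_2$. \qed
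\end{say}

\subsection*{Restrictions in low dimensions}{\ }

We now show that the lists in Theorems \ref{3fold.thm} and \ref{dual.thm} are complete, and that Theorem \ref{main.thm} is sharp.

\begin{say}[Dlt models]\label{dlt.say}
Let $(0\in X,\Delta)$ be an lc pair for which $0$ is an lc center. Assume that $\dim X=3$, or that $\Delta=0$ and the singularity is isolated. Then there is a crepant $\QQ$-factorial dlt model $(Y',\Delta')\to(X,\Delta)$ whose fiber over $0$ is a divisor $E=\bigcup E_i\subset\lfloor\Delta'\rfloor$.

To see this, take a $\QQ$-factorial dlt modification $(Y_1,\Delta_1)$ on which the sum $B_1$ of the divisors over $0$ is nonzero. Run the $(K_{Y_1}+\Delta_1-\epsilon B_1)$-MMP over $X$. This is possible in dimension 3, and by \cite{bchm} in the isolated case, where the pair is klt. We get $Y_2\supset B_2$ with $-B_2$ nef over $X$. Every contracted ray is positive on the transform of $B_1$, so its last component cannot be contracted. Thus $B_2\neq0$, and $B_2$ is the whole fiber by \cite[3.39]{km}. Since $B_2$ is $\QQ$-Cartier, any $\QQ$-factorial dlt modification of $(Y_2,\Delta_2)$ has the required property.

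By (\ref{facts.say}.2), $\pi_1(Y)\cong\pi_1(Y')\cong\pi_1(E)$ for every resolution $Y\to X$. By adjunction each $E_i$ underlies a logCY pair $(E_i,\Theta_i)$, and the components of the $E_i\cap E_j$ are components of $\lfloor\Theta_i\rfloor$. If $\Delta=0$ and the singularity is isolated, then $\Delta'=E$. In this case the dual complex $\DD(E)$ of $E$ is the dual complex of $X$, and the links of its vertices are the dual complexes of the $(E_i,\Theta_i)$.
\end{say}

\begin{say}[End of the proof of Theorem \ref{dual.thm}]\label{nec.say}
By (\ref{facts.say}.4), a 0-dimensional dual complex of a logCY pair has at most 2 points. Hence a 1-dimensional one is a circle or an interval. A 2-dimensional one is then a compact connected surface with $b_1=0$, that is, a sphere, a disc or $\RR\PP^2$. The dual complex $\DD(E)$ of an isolated lc singularity is connected and its links are pure dimensional, so it is pure dimensional. If its dimension is $\leq 3$, the above list of links shows that it is admissible. \qed
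\end{say}

\begin{say}[End of the proof of Theorem \ref{3fold.thm}]
Let $(0\in X)$ be an lc 3-fold germ, not necessarily isolated. Take $\Delta$ to be a suitable multiple, possibly zero, of a sum of general hyperplane sections through $0$, such that $(X,\Delta)$ is lc and $0$ is an lc center. We have to compute $\pi_1(E)$ for $E$ as in (\ref{dlt.say}).

The minimal resolution of $E_i$ has the same fundamental group as $E_i$, and its anticanonical class is $\QQ$-effective. So either it has torsion canonical class and $\Theta_i=0$, or it is birationally ruled. In the second case the base curve has genus $\leq1$ by (\ref{facts.say}.5). If $E$ is irreducible, it follows that $\pi_1(E)$ is $1$, $\ZZ/2$, $\ZZ^2$ or as in (\ref{3fold.thm}.2).

Assume that $E$ is reducible, so that every $E_i$ is birationally ruled. By adjunction, a component of $\lfloor\Theta_i\rfloor$ is rational or elliptic, and an elliptic one is disjoint from the others. If $\lfloor\Theta_i\rfloor$ is disconnected, it consists of two isomorphic curves by (\ref{facts.say}.4). Thus the double curves on a given $E_i$ have the same genus. Since $E$ is connected, all double curves of $E$ have the same genus.

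Suppose that they are rational. Then every $E_i$ is rational by (\ref{facts.say}.5). So all strata of $E$ are simply connected, and $\pi_1(E)\cong\pi_1(\DD(E))$. Each vertex link of $\DD(E)$ is a subcomplex of the dual complex of some $(E_i,\Theta_i)$, hence it embeds into a circle. Collapse triangles along free edges as long as possible. If none remain, then $\pi_1(E)$ is free. Otherwise the link of each vertex of a remaining triangle contains a cycle of remaining edges, which must be the whole original link. Then the remaining triangles form an open and closed subset, and $\DD(E)$ is a closed surface. Both cases are in (\ref{3fold.thm}.1).

Suppose that the double curves are elliptic. Then $E$ is a cycle or a chain. If $E_i$ contains two double curves, they are sections of its ruling, so both inclusions are isomorphisms on $\pi_1$. For a cycle we get $\pi_1(E)\cong\ZZ^2\rtimes_A\ZZ$, where $A$ is induced by an automorphism of an elliptic curve. This is (\ref{3fold.thm}.3).

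For a chain, $\pi_1(E)$ is the push-out of $\Lambda_1\leftarrow\Lambda\to\Lambda_2$, where $\Lambda\cong\ZZ^2$ is the fundamental group of a double curve and the $\Lambda_i$ are those of the two end components. If an end component is rational, then $\Lambda_i=1$. Otherwise it is ruled over an elliptic curve, and the double curve covers the base by (\ref{facts.say}.5). The degree is at most 2, since the boundary has degree 2 on a general fiber. So $\Lambda\to\Lambda_i\cong\ZZ^2$ is injective of index 1 or 2. The push-out is therefore $1$, $\ZZ/2$, $\ZZ^2$ or as in (\ref{3fold.thm}.4). \qed
\end{say}

\begin{prop}\label{sharp.prop}
Let $(0\in X)$ be an lc germ and $Y\to X$ a resolution.
\begin{enumerate}
\item If $X$ is an isolated 4-fold singularity, $K_X$ is Cartier and $\pi_1(Y)$ is Abelian, then $\pi_1(Y)$ has rank $\leq9$.
\item If $X$ is an isolated 4-fold singularity and $\pi_1(X\setminus\{0\})$ is Abelian, then this group has rank $\leq9$.
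\item If $X$ is a 3-fold, $X\setminus\{0\}$ is klt and $\pi_1(X\setminus\{0\})$ is Abelian, then this group has rank $\leq4$.
\end{enumerate}
\end{prop}

Proof. In (1) we may assume that $X$ is not klt. Take $E\subset Y'$ as in (\ref{dlt.say}). The Mayer--Vietoris spectral sequence, with rational coefficients, gives an exact sequence
$$
0\to H^1(\DD(E))\to H^1(E)\to\ker\bigl[\tsum_iH^1(E_i)\to\tsum_{i<j}H^1(E_i\cap E_j)\bigr].
$$
By (\ref{facts.say}.5), $b_1(E_i)\leq6$, and $H^1(E_i)\to H^1(E_i\cap E_j)$ is injective whenever $E_i\cap E_j\neq\emptyset$. An element of the kernel is thus determined by any one of its components. Hence $b_1(E)\leq b_1(\DD(E))+6$.

We claim that $\DD(E)$ is a manifold, possibly with boundary. By (\ref{nec.say}) we only need to exclude $\RR\PP^2$ as a link when $\dim\DD(E)=3$. A generator of $\omega_{Y'}(E)$ has a nonzero iterated residue at every 0-dimensional stratum, and it is alternating in the order of the 4 divisors. The two 0-dimensional strata on a 1-dimensional stratum have opposite residues. So the residues orient every link that is a closed surface, proving the claim.

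The group $\pi_1(\DD(E))$ is a quotient of $\pi_1(E)$, hence Abelian. An Abelian fundamental group of a compact manifold of dimension $\leq3$ has rank $\leq3$; see \cite[Chap.9]{hem}. This proves (1).

For (2) and (3), choose $Y$ such that the fiber over $0$ is a simple normal crossing divisor $B=\bigcup B_i$. By (\ref{facts.say}.2), $\pi_1(X\setminus\{0\})\cong\pi_1(Y\setminus B)$, and this group surjects onto $\pi_1(Y)$. In the exact sequence
$$
0\to H^1(Y,\QQ)\to H^1(Y\setminus B,\QQ)\to\tsum_i\QQ[B_i]\to H^2(Y,\QQ)
$$
the last map is injective by the negativity lemma \cite[3.39]{km}. Thus $\pi_1(Y)$ is Abelian of the same rank as $\pi_1(X\setminus\{0\})$. Now (3) follows from Theorem \ref{3fold.thm}. In (2) we first pass to the index 1 cover, which replaces $\pi_1(X\setminus\{0\})$ by a subgroup of finite index, and then apply (1). \qed

\subsection*{Questions}{\ }

Two natural problems are not settled by these results.

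\begin{ques}
Which polyhedra of dimension $\geq4$ are dual complexes of isolated lc singularities?
\end{ques}

Comments: Theorem \ref{dual.thm} says that up to dimension 3, apart from connectedness, the only conditions are local. In higher dimensions (\ref{lc.prop}) gives many examples, but it needs a framing. A full answer would also have to determine which quotients of spheres occur as links.

\begin{ques}
Which groups are fundamental groups of links of isolated lc singularities of dimension 3 or 4?
\end{ques}

Comments: In dimension 4 we get all closed 3-manifold groups, and more generally all the groups $\pi_1(F^\circ)$ of (\ref{dual.thm}.2). Every finitely presented group is a quotient of one of these by a subgroup generated by involutions. On the other hand, by (\ref{sharp.prop}), not every group occurs. The numerical bounds there are unlikely to be optimal.

\begin{thebibliography}{KKMS73}

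\bibitem[Arm68]{arm}
M.~A. Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. \textbf{64} (1968), 299--301.

\bibitem[Art69]{art}
M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{36} (1969), 23--58.

\bibitem[BCHM10]{bchm}
C.~Birkar, P.~Cascini, C.~D. Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[dFKX17]{dfkx}
T.~de~Fernex, J.~Koll\'ar, and C.~Xu, \emph{The dual complex of singularities}, Adv. Stud. Pure Math. \textbf{74} (2017), 103--129.

\bibitem[FM23]{fm}
F.~Figueroa and J.~Moraga, \emph{Fundamental groups of low-dimensional lc singularities}, arXiv:2302.11790, 2023.

\bibitem[Har10]{har}
R.~Hartshorne, \emph{Deformation theory}, Graduate Texts in Mathematics, vol. 257, Springer, 2010.

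\bibitem[Hem76]{hem}
J.~Hempel, \emph{3-manifolds}, Ann. of Math. Studies, vol.~86, Princeton University Press, 1976.

\bibitem[Kap13]{kap}
M.~Kapovich, \emph{Dirichlet fundamental domains and topology of projective varieties}, Invent. Math. \textbf{194} (2013), 631--672.

\bibitem[KK14]{kk}
M.~Kapovich and J.~Koll\'ar, \emph{Fundamental groups of links of isolated singularities}, J. Amer. Math. Soc. \textbf{27} (2014), 929--952.

\bibitem[KKMS73]{kkms}
G.~Kempf, F.~Knudsen, D.~Mumford, and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Mathematics, vol. 339, Springer, 1973.

\bibitem[KM98]{km}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics, vol. 134, Cambridge University Press, 1998.

\bibitem[Kol11]{kol11}
J.~Koll\'ar, \emph{New examples of terminal and log canonical singularities}, arXiv:1107.2864, 2011.

\bibitem[Kol13]{kol13}
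J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Mathematics, vol. 200, Cambridge University Press, 2013.

\bibitem[Kol14]{kol14}
J.~Koll\'ar, \emph{Simple normal crossing varieties with prescribed dual complex}, Algebr. Geom. \textbf{1} (2014), 57--68.

\bibitem[KX16]{kx}
J.~Koll\'ar and C.~Xu, \emph{The dual complex of Calabi--Yau pairs}, Invent. Math. \textbf{205} (2016), 527--557.

\bibitem[Laz04]{laz}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[PP12]{pp}
D.~Panov and A.~Petrunin, \emph{Telescopic actions}, Geom. Funct. Anal. \textbf{22} (2012), 1814--1831.

\bibitem[Tak03]{tak}
S.~Takayama, \emph{Local simple connectedness of resolutions of log-terminal singularities}, Internat. J. Math. \textbf{14} (2003), 825--836.

\bibitem[Zha05]{zha}
Q.~Zhang, \emph{On projective varieties with nef anticanonical divisors}, Math. Ann. \textbf{332} (2005), 697--703.

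\end{thebibliography}

\end{document}
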